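\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\def\B{\mathcal{B}}
\def\Q{\mathcal{Q}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\dist{\operatorname{dist}}
\def\logarea{\operatorname{logarea}}
\begin{document}
\title{Invariant line fields on Julia sets of entire functions of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Julia set of an entire function of order one with bounded singular set can carry an invariant line field. The criterion behind this result also gives invariant line fields for the Weierstra{\ss} $\sigma$-functions of the square and hexagonal lattices and, almost surely, for random entire functions of any prescribed finite positive order.
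\end{abstract}

\section{Introduction and results}\label{intro}

For a transcendental entire function $f$ we write $F(f)$ for the \emph{Fatou set}, $J(f)$ for the \emph{Julia set} and $I(f)$ for the \emph{escaping set}, which consists of the points where the iterates $f^n$ tend to $\infty$. Background can be found in \cite{Ber93,BR}. An \emph{invariant line field} on a set $E$ of positive area with $f^{-1}(E)=E$ is a measurable function $\mu$ on $E$ such that $|\mu|=1$ and
\[
f^*\mu(z):=\mu(f(z))\frac{\overline{f'(z)}}{f'(z)}=\mu(z)
\]
almost everywhere. We say that $J(f)$ \emph{carries} such a field if $E\subset J(f)$. In this case the measurable Riemann mapping theorem yields quasiconformal conjugacies from $f$ to entire functions which are conformal on the Fatou set, but not on the whole plane. This is why line fields play a central role in questions of rigidity and of density of hyperbolicity~\cite{MSS}.

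It is conjectured that the Julia set carries no invariant line field if $f$ is a polynomial or has only finitely many critical and asymptotic values; see \cite{EL92} and \cite[Section~8.6]{BR}. Some hypothesis is needed here, since Eremenko and Lyubich~\cite{EL87} used approximation theory to construct an entire function with an invariant line field on $I(f)\cap J(f)$. Between these two situations lies the \emph{Eremenko--Lyubich class} $\B$ of transcendental entire functions whose critical and finite asymptotic values form a bounded set. Rempe~\cite[Theorem~1.2]{Rem} proved that a function in $\B$ has no invariant line field on its escaping set. Line fields on the whole Julia set were excluded under non-recurrence conditions by Graczyk, Kotus and \'Swi\k{a}tek~\cite{GKS} and by Rempe and van Strien~\cite{RvS}. For recent accounts see \cite[Section~8.6]{BR} and~\cite{FP}.

These results leave open whether boundedness of the singular set alone excludes invariant line fields on the Julia set. We know of no earlier example in~$\B$, and of none of finite order. Our main result answers this question.

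\begin{theorem}\label{t1}
There exists $f\in\B$ of order $1$ whose Julia set carries an invariant line field.
\end{theorem}

The orbits that support our line field are unbounded but do not tend to~$\infty$, in accordance with Rempe's theorem. The situation thus resembles that of wandering domains. In $\B$ these cannot escape~\cite{EL92}, but Bishop~\cite{Bis} showed that oscillating ones exist.

Our next results, and the area estimate in the proof of Theorem~\ref{t1}, use a method of Bergweiler~\cite{Ber18} for showing that Julia sets have positive area. To describe it, let $\Delta=\{z\colon |z|\geq 1\}$ and put
\[
\Lambda f(z)=\frac{zf'(z)}{f(z)},\qquad d\lambda=\frac{dx\,dy}{|z|^2},\qquad \logarea A=\int_A d\lambda .
\]
Extending a theorem of McMullen~\cite{McM} on the sine family, Bergweiler \cite[Theorem~1.1]{Ber18} proved that $\logarea(\Delta\backslash I(f))<\infty$ if $f$ has finite order $\rho$ and, for some $\varepsilon>0$,
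\begin{equation}\label{1a}
\logarea\{z\in\Delta\colon |\Lambda f(z)|<|z|^{\rho/2+\varepsilon}\ \text{or}\ |f(z)|<(1+\varepsilon)|z|\}<\infty .
\end{equation}
His idea is to compare $|\Lambda f|^2$ with the number of preimages of a point. The change of variables formula then shows that taking preimages shrinks logarithmic area, and no distortion theorem is needed. We will see that the same inequality controls the rotation which $\Lambda f$ accumulates along an orbit.

\begin{theorem}\label{t2}
Let $f$ be a transcendental entire function of finite order $\rho$ which satisfies \eqref{1a} for some $\varepsilon>0$. Suppose that
\begin{equation}\label{1b}
\int_\Delta \sin^2(\arg\Lambda f)\,d\lambda<\infty .
\end{equation}
Then $f$ has an invariant line field on a set $E\subset I(f)$ with $\logarea(\Delta\backslash E)<\infty$. If all components of $F(f)$ are simply connected, then $E\subset J(f)$.
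\end{theorem}

Condition \eqref{1b} holds for some familiar functions. The first example is the Weierstra{\ss} $\sigma$-function. That its Julia set has positive area for the following lattices is contained in~\cite{Ber18}.

\begin{theorem}\label{t3}
Let $f$ be the $\sigma$-function of the lattice $\Z+\tau\Z$, where $\tau=i$ or $\tau=e^{2\pi i/3}$. Then $f$ has an invariant line field on a set $E\subset I(f)\cap J(f)$ with $\logarea(\Delta\backslash E)<\infty$.
\end{theorem}

The second example shows that such line fields are typical in a probabilistic sense. For $\rho=2$ it is the Gaussian entire function studied in~\cite{HKPV}.

\begin{theorem}\label{t4}
Let $\rho>0$ and let $\xi_0,\xi_1,\dots$ be independent standard complex Gaussian variables. Then almost surely the function
\[
f(z)=\sum_{n=0}^\infty \frac{\xi_n z^n}{(n!)^{1/\rho}}
\]
has order $\rho$ and satisfies the conclusion of Theorem~$\ref{t3}$.
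\end{theorem}

All four theorems rest on a criterion in which $f$ is replaced by a sequence of return maps. The \emph{grand orbit} of a set $T$ is the union of the sets $f^{-k}(f^l(T))$ with $k,l\geq 0$.

\begin{theorem}\label{t5}
Let $f$ be a transcendental entire function. For $n\geq 0$ let $X_n\subset\Delta$ be a Borel set and let $G_n=f^{k_n}$, where $k_n\in\N$. Suppose that $G_n(X_n)\subset\Delta$, that $|\Lambda G_n|\geq 3/2$ on $X_n$, and that $f^k(X_n)$ does not meet $\bigcup_m X_m$ for $0<k<k_n$. Let $\theta_n>0$ be such that
\begin{equation}\label{1c}
\sum_{z\in X_n,\;G_n(z)=w}\frac{1}{|\Lambda G_n(z)|^2}\leq\theta_n\quad\text{for all }w,
\end{equation}
and put $\Theta_n=\theta_0\cdots\theta_{n-1}$, with $\Theta_0=1$. Assume that
\begin{equation}\label{1d}
L:=\sum_{n=0}^\infty\Theta_{n+1}\logarea(G_n(X_n)\backslash X_{n+1})<\logarea X_0
\end{equation}
and
\begin{equation}\label{1e}
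\sum_{n=0}^\infty\left(\Theta_n\int_{X_n}\sin^2(\arg\Lambda G_n)\,d\lambda\right)^{1/2}<\infty .
\end{equation}
Let $T$ be the set of all $z\in X_0$ such that $(G_{n-1}\circ\dots\circ G_0)(z)\in X_n$ for all $n\geq 1$.

Then $\logarea(X_0\backslash T)\leq L$, and $f$ has an invariant line field on a subset $E$ of the grand orbit of $T$ which contains almost all points of~$T$. If all components of $F(f)$ are simply connected, then $E\subset J(f)$.
\end{theorem}

To apply this in the class $\B$ we show that return maps can be prescribed almost at will. We write $D(a,r)$ for the open disk with center $a$ and radius~$r$.

\begin{theorem}\label{t6}
For $j\geq 0$ let $K_j\subset D(0,1/8)$ be compact with connected complement, let $\phi_j$ be holomorphic near $K_j$ with $\phi_j(K_j)\subset D(0,1/8)$, and let $0<\varepsilon_j<1/8$. Then there exist $f\in\B$ of order $1$, bounded in the left half-plane, numbers $R_j\geq 2$ with $R_{j+1}\geq R_j^2$, and $k_j\in\N$ such that
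\begin{equation}\label{1f}
f^{k_j}(-R_je^u)=-R_{j+1}e^{F_j(u)}\quad\text{with}\quad |F_j(u)-\phi_j(u)|<\varepsilon_j
\end{equation}
for $u\in K_j$. Moreover, if $u\in K_j$ and $0<k<k_j$, then $f^k(-R_je^u)$ lies in none of the sets $\{-R_ie^v\colon |v|\leq 1/4\}$, $i\geq 0$.
\end{theorem}

Prescribed wandering dynamics has been realized by general entire and meromorphic functions; see~\cite{EMR} and the references there. The point of Theorem~\ref{t6} is that $f$ lies in $\B$ and has finite order. As in the constructions of wandering domains in~$\B$ in \cite{Bis,FJL,MS}, orbits alternate between long expanding excursions and one strongly contracting step, and the parameters are found by a fixed point argument. Those papers use quasiconformal surgery, whereas our function is a series of elementary functions. For non-autonomous polynomial iteration, line fields on Julia sets were found by Comerford~\cite{Com}.

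\section{Proofs of Theorems \ref{t2}--\ref{t5}}

\begin{proof}[Proof of Theorem~\ref{t5}]
Put $H_n=G_{n-1}\circ\dots\circ G_0$, with $H_0(z)=z$. Let $T_n$ be the set of all $z$ with $H_j(z)\in X_j$ for $0\leq j\leq n$, so that $T=\bigcap_n T_n$.

The first step is the argument of \cite[proof of Theorem~1.3]{Ber18}. For a Borel function $\varphi\geq 0$, the change of variables formula and \eqref{1c} give
\[
\int_{X_n}\varphi\circ G_n\,d\lambda
=\int\varphi(w)\sum_{z\in X_n,\;G_n(z)=w}\frac{1}{|\Lambda G_n(z)|^2}\,d\lambda(w)
\leq\theta_n\int\varphi\,d\lambda .
\]
By induction,
\begin{equation}\label{2a}
\int_{T_n}\varphi\circ H_{n+1}\,d\lambda\leq\Theta_{n+1}\int\varphi\,d\lambda .
\end{equation}
Now $H_{n+1}$ maps $T_n\backslash T_{n+1}$ into $G_n(X_n)\backslash X_{n+1}$. Taking for $\varphi$ the characteristic function of the latter set and summing over $n$, we obtain $\logarea(X_0\backslash T)\leq L$. By \eqref{1d}, the set $T$ has positive area.

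Next let $\alpha_n=|\sin\arg\Lambda G_n|$ on $X_n$ and $\alpha_n=0$ elsewhere. By \eqref{2a},
\[
\int_T(\alpha_n\circ H_n)^2\,d\lambda\leq\Theta_n\int\alpha_n^2\,d\lambda .
\]
Thus \eqref{1e} and Minkowski's inequality show that $\sum_n\alpha_n(H_n(z))<\infty$ on a Borel set $T'\subset T$ of full measure in~$T$. Consider the radial field $\nu(z)=z/\overline z$. The chain rule gives
\[
H_n^*\nu(z)=\nu(z)\prod_{j=0}^{n-1}\frac{\overline{\Lambda G_j(H_j(z))}}{\Lambda G_j(H_j(z))}\quad\text{for }z\in T .
\]
The $j$-th factor has modulus $1$ and differs from $1$ by $2\alpha_j(H_j(z))$. Hence $H_n^*\nu$ converges on~$T'$.

Let $E$ be the grand orbit of $T'$, with the countable grand orbit of the critical points removed. Put $U=\bigcup_m X_m$. By hypothesis, the orbit of a point of $T$ visits $U$ exactly at the times $k_0+\dots+k_{n-1}$, $n\geq 0$. Therefore the limit
\[
\mu(z)=\lim_{k\to\infty,\;f^k(z)\in U}(f^k)^*\nu(z)
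\]
exists for $z\in T'$. Away from critical points, it exists at $z$ if and only if it exists at $f(z)$, and then $\mu(z)=f^*\mu(z)$. So $\mu$ is an invariant line field on~$E$.

Finally, suppose that all components of $F(f)$ are simply connected and that $z\in T\cap F(f)$. As in \cite[Theorem~3.1]{Six}, we show that this is incompatible with the growth of $\Lambda H_n(z)$. The Schwarz--Pick lemma and Koebe's one quarter theorem yield
\[
|H_n'(z)|\leq\frac{4\dist(H_n(z),J(f))}{\dist(z,J(f))}=O(|H_n(z)|),
\]
since $|H_n(z)|\geq 1$. Thus $\Lambda H_n(z)$ is bounded, although $|\Lambda H_n(z)|\geq(3/2)^n$. This contradiction shows that $T\subset J(f)$, and hence $E\subset J(f)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Let $W$ be the set in \eqref{1a} and put $X=\{z\colon |z|\geq R\}\backslash W$, with $R$ large. For large $r$, the function $f$ takes every value at most $r^{\rho+\varepsilon}$ times in $D(0,r)$; see \cite[proof of Theorem~1.1]{Ber18}, which follows~\cite{HS}. Splitting $X$ into dyadic annuli we find that
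\[
\sum_{z\in X,\;f(z)=w}\frac1{|\Lambda f(z)|^2}\leq\sum_{k=0}^\infty\frac{(2^{k+1}R)^{\rho+\varepsilon}}{(2^kR)^{\rho+2\varepsilon}}\leq\frac12
\]
if $R$ is large. Also, $|\Lambda f|\geq 3/2$ on $X$ and $f(X)\backslash X\subset W$. We apply Theorem~\ref{t5} with $X_n=X$, $G_n=f$ and $\theta_n=1/2$. Then $L\leq\logarea W<\infty=\logarea X$, and \eqref{1e} follows from~\eqref{1b}. Since $|f(z)|\geq(1+\varepsilon)|z|$ on $X$, we have $T\subset I(f)$ and thus $E\subset I(f)$. As $\Delta\backslash X$ and $X\backslash T$ have finite logarithmic area, so does $\Delta\backslash E$.
\end{proof}

Theorems~\ref{t3} and~\ref{t4} follow from the next lemma, in which $M(r)$ denotes the maximum modulus of~$f$.

\begin{lemma}\label{la1}
Let $f$ be entire and let $\rho,c,C>0$. Suppose that $\log M(r)\leq Cr^\rho$ for large $r$ and that
\begin{equation}\label{2b}
\log|f(z)|\geq c|z|^\rho,\quad\re\Lambda f(z)\geq c|z|^\rho,\quad|\im\Lambda f(z)|\leq C|z|^{3\rho/4}
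\end{equation}
for all $z\in\Delta$ outside a set of finite logarithmic area. Then $f$ has order $\rho$ and satisfies the conclusion of Theorem~$\ref{t3}$.
\end{lemma}

\begin{proof}
For large $r$ the exceptional set does not cover $\{z\colon r/2\leq|z|\leq r\}$. Hence
\begin{equation}\label{2c}
c2^{-\rho}r^\rho\leq\log M(r)\leq Cr^\rho ,
\end{equation}
so $f$ has order $\rho$. Condition \eqref{1a} holds with $\varepsilon=\rho/4$. Off the exceptional set we have $\sin^2(\arg\Lambda f(z))=O(|z|^{-\rho/2})$, which gives~\eqref{1b}.

By Theorem~\ref{t2} it remains to exclude multiply connected components of $F(f)$. If one exists, then by results of Baker~\cite{Bak} and Zheng~\cite{Zhe} there are annuli $\{z\colon p_n<|z|<q_n\}$, with $p_n\to\infty$ and $q_n/p_n\to\infty$, on which $|f|>1$. There $\log|f|$ is positive and harmonic. With $s_n=\sqrt{p_nq_n}$, Harnack's inequality gives $\log M(Ks_n)\sim\log M(s_n)$ for every fixed $K>1$. For large $K$ this contradicts~\eqref{2c}.
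\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
Let $\zeta=\sigma'/\sigma$ and $B=\pi/\im\tau$. By the quasi-periodicity of $\zeta$ and Legendre's relation, there is a constant $A$ such that $\zeta(z)-Az-B\overline z$ is periodic with respect to the lattice. Multiplication by $\tau$ preserves the lattice, so $\tau\zeta(\tau z)=\zeta(z)$. It follows that $A(\tau^2-1)z$ is periodic, and thus $A=0$.

The function $h(z)=\log|\sigma(z)|-B|z|^2/2$ satisfies $2\,\partial h/\partial z=\zeta(z)-B\overline z$. Hence $h(z+1)-h(z)$ and $h(z+\tau)-h(z)$ are constant. Since $h$ is even, both constants vanish. Denoting by $d(z)$ the distance from $z$ to the lattice, we conclude that
\[
\log|\sigma(z)|=\frac B2|z|^2+\log d(z)+O(1),\qquad
\Lambda\sigma(z)=B|z|^2+O\!\left(\frac{|z|}{d(z)}\right).
\]
The set $\{z\in\Delta\colon d(z)<|z|^{-1/2}\}$ has finite logarithmic area, because the sum of $|w|^{-3}$ over the non-zero lattice points $w$ converges. So Lemma~\ref{la1} applies with $\rho=2$.
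\end{proof}

\begin{proof}[Proof of Theorem~\ref{t4}]
Put
\[
V(r)=\sum_{n=0}^\infty\frac{r^{2n}}{(n!)^{2/\rho}},\qquad a(r)=\frac{rV'(r)}{2V(r)},\qquad b(r)=\frac{ra'(r)}2 .
\]
Stirling's formula gives $\log V(r)\sim 2r^\rho/\rho$. Since $\log V$ is convex in $\log r$, we also have $a(r)\sim r^\rho$. Note that $a(r)$ and $b(r)$ are the mean and the variance of $n$ with respect to the weights $r^{2n}(n!)^{-2/\rho}/V(r)$. Thus, for fixed $z$ with $|z|=r$,
\[
Z_1=\frac{f(z)}{\sqrt{V(r)}}\quad\text{and}\quad Z_2=\frac{zf'(z)-a(r)f(z)}{\sqrt{b(r)V(r)}}
\]
are uncorrelated, hence independent, standard complex Gaussian variables. We have $\Lambda f(z)-a(r)=\sqrt{b(r)}\,Z_2/Z_1$. The probability that $|Z_2/Z_1|>t$ is $1/(1+t^2)$, and the probability that $|Z_1|<t$ is at most~$t^2$. Hence the inequalities
\begin{equation}\label{2d}
|\Lambda f(z)-a(r)|\leq a(r)^{3/4}\quad\text{and}\quad|f(z)|\geq V(r)^{1/4}
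\end{equation}
both hold with probability at least $1-b(r)a(r)^{-3/2}-V(r)^{-1/2}$. Now
\[
\int_1^\infty\left(\frac{b(r)}{a(r)^{3/2}}+\frac1{\sqrt{V(r)}}\right)\frac{dr}r
=\frac1{\sqrt{a(1)}}+\int_1^\infty\frac{dr}{r\sqrt{V(r)}}<\infty .
\]
By Fubini's theorem, almost surely \eqref{2d} holds in $\Delta$ outside a set of finite logarithmic area. This gives~\eqref{2b}. Moreover, $|\xi_n|=O(2^n)$ almost surely by the Borel--Cantelli lemma, and then the Cauchy--Schwarz inequality yields $M(r)=O(\sqrt{V(4r)})$. So Lemma~\ref{la1} applies.
\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t6}}

We write $\re^+z=\max\{\re z,0\}$. Our function will be of the following type.

\begin{lemma}\label{la2}
Let $g$ be entire with $|g(z)|\leq C\exp(\frac12\re^+z)$ for all $z$. Then
\begin{equation}\label{3a}
f(z)=e^{z-10}+g(z)
\end{equation}
is in $\B$, has order $1$ and is bounded in the left half-plane.
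\end{lemma}

\begin{proof}
By Cauchy's inequality, $g'$ satisfies a bound of the same form. So there exists $x_0$ such that $|g(z)|$ and $|g'(z)|$ are at most $|e^{z-10}|/2$ for $\re z\geq x_0$. In this half-plane $f$ has no critical points, and $f=e^\Phi$ with a holomorphic function $\Phi(z)=z+O(1)$. For $\re z\leq x_0$ we have $|f(z)|\leq M$ with some constant~$M$. Thus the critical values have modulus at most~$M$.

Suppose that $f(z)\to a\in\C$ along a curve tending to $\infty$, with $|a|>M$. Then the curve eventually stays in the half-plane $\re z>x_0$, and $\Phi$ has a finite limit along it. This is impossible, so $f\in\B$. The other claims are clear.
\end{proof}

For $M>0$ let $\Q(M)$ be the set of entire functions $Q$ satisfying
\[
|Q(\xi)|\leq M\min\{|\xi|,|\xi|^{-1}\}\exp(M\re^+\xi)\quad\text{for all }\xi\neq 0 .
\]

\begin{lemma}\label{la3}
Let $K\subset D(0,1/4)$ be compact with connected complement, let $\phi$ be holomorphic near $K$ and let $\varepsilon>0$. Then there exist $M>0$ and $P\in\Q(M)$ such that $|P(-e^u)-\phi(u)|<\varepsilon$ for $u\in K$.

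Moreover, there exist $C_1>0$ and, for all large $n$, functions $I_n\in\Q(2^{n^2})$ such that $|I_n(-e^u)-u|\leq C_12^{-n}$ for $|u|\leq 1/4$.
\end{lemma}

\begin{proof}
For a polynomial $p$ put $Q_p(\xi)=\xi^{-1}(e^\xi-1)^2p(e^\xi)$. We have $|e^\xi-1|\leq\min\{|\xi|,2\}\exp(\re^+\xi)$. Hence $Q_p\in\Q(M)$ if $M\geq\deg p+2$ and $M\geq4\|p\|$, where $\|p\|$ is the sum of the moduli of the coefficients.

The map $u\mapsto v=\exp(-e^u)$ is univalent for $|u|\leq 1/4$, with inverse $u=\log(-\log v)$, and it satisfies $|ev-1|\leq\exp(e^{1/4}-1)-1<1/3$ there. Since
\[
Q_p(-e^u)=\frac{(v-1)^2}{\log v}\,p(v),
\]
the first claim follows from Runge's theorem, applied on the image of~$K$.

For the second claim, note that $\log(-\log v)(v-1)^{-2}\log v$ is holomorphic in $D(1/e,1/e)$. Let $p_n$ be its Taylor polynomial of degree $n$ at~$1/e$. By Cauchy's inequalities, the error is $O(2^{-n})$ for $|ev-1|\leq1/3$, and $\|p_n\|=O(8^n)$. So $I_n=Q_{p_n}$ has the required properties.
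\end{proof}

The next lemma contains the construction. We put $r_n=\exp(2^n)$.

\begin{lemma}\label{la4}
There exist $n_0\in\N$ and $C_0>0$ with the following property. Given $Q_n\in\Q(2^{n^2})$ for $n\geq n_0$, there is a function $f$ as in Lemma~$\ref{la2}$ such that, whenever $n\geq n_0$, $|u|\leq1/4$ and $|Q_n(-e^u)|\leq1/3$, we have
\begin{equation}\label{3b}
\re f^k(-r_ne^u)>4\quad\text{for }1\leq k\leq n^2+2
\end{equation}
and
\begin{equation}\label{3c}
f^{n^2+3}(-r_ne^u)=-r_{n+1}e^{u'}\quad\text{with}\quad|u'-Q_n(-e^u)|\leq C_02^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
All implied constants below are absolute, and $n_0$ is a sufficiently large absolute constant.

\emph{A family of functions.} Put $s_n=r_n^{3/4}$, so that $s_n<r_n<s_{n+1}=r_n^{3/2}$. The function $\kappa(\xi)=(e^\xi-1)/\xi=\int_0^1e^{t\xi}dt$ satisfies
\begin{equation}\label{3d}
|\kappa(\xi)|\leq\min\{1,2/|\xi|\}\exp(\re^+\xi),\qquad|\kappa(\xi)-1|\leq|\xi|\exp(\re^+\xi).
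\end{equation}
Given sequences $(w_n)$ and $(b_n)$ with
\begin{equation}\label{3e}
|w_n|\leq15\quad\text{and}\quad|b_n|\leq2^{-n^2}\quad\text{for }n\geq n_0,
\end{equation}
we define $f$ by \eqref{3a}, where $g=\sum_{n\geq n_0}g_n$ and
\[
g_n(z)=w_n\left(\kappa\!\left(\frac z{s_{n+1}}\right)-\kappa\!\left(\frac z{s_n}\right)\right)+b_nQ_n\!\left(\frac z{r_n}\right).
\]
By \eqref{3d}, \eqref{3e} and the definition of $\Q(2^{n^2})$,
\begin{equation}\label{3f}
|g_n(z)|\leq61\min\left\{1,\frac{|z|}{s_n},\frac{s_{n+1}}{|z|}\right\}\exp\!\left(\tfrac12\re^+z\right).
\end{equation}
Since $s_{n+1}\geq2s_n$, the series converges locally uniformly and
\begin{equation}\label{3g}
|g(z)|\leq400\min\left\{1,\frac{|z|}{s_{n_0}}\right\}\exp\!\left(\tfrac12\re^+z\right).
\end{equation}
So Lemma~\ref{la2} applies to~$f$.

Let $z=-r_ne^u$ with $|u|\leq1/4$. Then $\re z\leq-r_n/2$. By \eqref{3f}, the terms $g_m(z)$ with $m<n$ add up to $O(s_n/r_n)$, and those with $m>n$ add up to $O(r_n/s_{n+1})$. By \eqref{3d}, the coefficient of $w_n$ in $g_n(z)$ is $1+O(s_n/r_n+r_n/s_{n+1})$. Therefore
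\begin{equation}\label{3h}
f(-r_ne^u)=w_n+b_nQ_n(-e^u)+O(r_n^{-1/4}).
\end{equation}

\emph{Inverse branches.} In the half-strip given by $\re z>8$ and $|\im z|<9$ we have $f(z)=e^{\Phi(z)-10}$ with $\Phi(z)=z+\log(1+g(z)e^{10-z})$. By \eqref{3g},
\[
\Phi(z)-z=O\!\left(s_{n_0}^{-1}e^{-\re z/4}\right)
\]
there. Rouch\'e's theorem and Cauchy's inequality show that $\Phi$ has a univalent inverse $\Psi$ on $S=\{t\colon\re t>11,\ |\im t|<6\}$, with
\begin{equation}\label{3i}
f(\Psi(t))=e^{t-10}\quad\text{and}\quad|\Psi(t)-t|+|\Psi'(t)-1|\leq\tfrac14e^{-\re t/4}.
\end{equation}
On $H=\{w\colon\re w>4\}$ put $\ell(w)=\Psi(10+\log w)$, using the principal logarithm. Then $\ell$ is a branch of $f^{-1}$ which maps $H$ into itself, and
\begin{equation}\label{3j}
\frac1{2|w|}\leq|\ell'(w)|\leq\frac2{|w|}\leq\frac12 .
\end{equation}
Since $|\ell(12)-12|<1$, it follows that
\begin{equation}\label{3k}
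|\ell^k(w)-12|\leq2^{-k}|w-12|+2\quad\text{for }w\in H\text{ and }k\geq0 .
\end{equation}

Put $t_n=10+2^{n+1}+\pi i$ and
\[
\psi_n(u)=\ell^{n^2+1}(\Psi(t_n+u))\quad\text{for }|u|<2 .
\]
Then
\begin{equation}\label{3l}
f^k(\psi_n(u))\in H\ \text{ for }0\leq k\leq n^2+1,\qquad f^{n^2+2}(\psi_n(u))=-r_{n+1}e^u .
\end{equation}
By \eqref{3k}, all points $\ell^k(\Psi(t_n))$ have modulus at most $2^{n+2}$. Thus \eqref{3i}--\eqref{3k} give
\begin{equation}\label{3m}
|\psi_n(0)|\leq15\quad\text{and}\quad2^{-2n^3}\leq|\psi_n'(0)|\leq2^{-n^2}.
\end{equation}
Moreover, \eqref{3i} shows that $\Psi(t_n+u)=\Psi(t_n)+u+O(2^{-n})$ for $|u|\leq1$ and that $\Psi'(t_n)=1+O(2^{-n})$. Since $\ell^{n^2+1}$ is univalent in $D(\Psi(t_n),2^n)$, Koebe's distortion theorem yields
\begin{equation}\label{3n}
\psi_n(u)=\psi_n(0)+\psi_n'(0)\left(u+O(2^{-n})\right)\quad\text{for }|u|\leq1 .
\end{equation}

\emph{Choice of the parameters.} The sequences satisfying \eqref{3e} form a convex set which is compact in the product topology. By \eqref{3m}, the map
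\[
(w_n,b_n)_{n\geq n_0}\mapsto(\psi_n(0),\psi_n'(0))_{n\geq n_0}
\]
sends this set into itself. The map is continuous: by \eqref{3f}, coordinatewise convergence of the parameters implies locally uniform convergence of $f$, and hence of $\Psi$, $\ell$ and each~$\psi_n$. By the Schauder--Tychonoff theorem we may therefore choose the parameters such that $w_n=\psi_n(0)$ and $b_n=\psi_n'(0)$ for all $n\geq n_0$.

Since $r_n^{-1/4}=\exp(-2^{n-2})\leq2^{-2n^3-n}$, we deduce from \eqref{3h} and \eqref{3m} that
\[
f(-r_ne^u)=w_n+b_n\left(Q_n(-e^u)+O(2^{-n})\right).
\]
If $|Q_n(-e^u)|\leq1/3$, then \eqref{3n} and Rouch\'e's theorem show that $f(-r_ne^u)=\psi_n(u')$ for some $u'=Q_n(-e^u)+O(2^{-n})$. Now \eqref{3b} and \eqref{3c} follow from~\eqref{3l}.
\end{proof}

Lemma~\ref{la4} limits the size of $Q_n$, while Runge's theorem gives no bound. We get around this by inserting approximations of the identity until $n$ is large enough for the next prescribed map.

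\begin{proof}[Proof of Theorem~\ref{t6}]
By Lemma~\ref{la3} there exist $P_j\in\Q(M_j)$ such that $|P_j(-e^u)-\phi_j(u)|<\varepsilon_j/2$ on~$K_j$. Put $C_2=C_0+C_1$. Choose integers $n_0\leq m_0<m_1<\dots$ such that $I_n$ is defined for $n\geq m_0$ and
\[
2^{m_j^2}\geq M_j\quad\text{and}\quad4C_22^{-m_j}<\varepsilon_j\quad\text{for all }j .
\]
Let $Q_{m_j}=P_j$, let $Q_n=I_n$ for all other $n>m_0$, and let $Q_n=0$ for $n<m_0$. Take $f$ from Lemma~\ref{la4} and put
\[
R_j=r_{m_j}\quad\text{and}\quad k_j=\sum_{n=m_j}^{m_{j+1}-1}(n^2+3).
\]

Let $u\in K_j$ and apply \eqref{3c} successively for $n=m_j,\dots,m_{j+1}-1$. After the first step, $u'$ differs from $\phi_j(u)$ by at most $\varepsilon_j/2+C_02^{-m_j}$. Each later step moves it by at most $C_22^{-n}$. Thus its distance from $\phi_j(u)$ never exceeds $\varepsilon_j/2+2C_22^{-m_j}<\varepsilon_j$. In particular, it stays in $D(0,1/4)$ and the hypotheses of Lemma~\ref{la4} hold at every step. This proves~\eqref{1f}.

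By \eqref{3b} and \eqref{3c}, each intermediate point of the orbit either lies in the right half-plane or has the form $-r_ne^v$ with $m_j<n<m_{j+1}$ and $|v|\leq1/4$. This proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Put $c=1/16$ and $\gamma_j=2^{-j}c/100$. Let $\Sigma$ be the square given by $|\re u|\leq c$ and $|\im u|\leq c$. Let $K_j$ consist of the points $u$ for which both $|\re u|$ and $|\im u|$ lie in $[\gamma_j,c]$, and define $Y_j$ in the same way with the interval $[2\gamma_j,c-\gamma_j]$. Each of these sets consists of four disjoint closed squares. Near $K_j$ put
\[
\phi_j(u)=2u-c\,(\operatorname{sgn}\re u+i\operatorname{sgn}\im u).
\]
Then $\phi_j(K_j)\subset\Sigma\subset D(0,1/8)$. Let $f$ be given by Theorem~\ref{t6} with $\varepsilon_j=\gamma_j^2$.

The function $F_j$ in \eqref{1f} is holomorphic in the interior of~$K_j$. We have $F_j(Y_j)\subset\Sigma$, and Cauchy's inequality gives
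\begin{equation}\label{3o}
|F_j'(u)-2|\leq\gamma_j\quad\text{for }u\in Y_j .
\end{equation}
In particular, $\re F_j'>0$ on $Y_j$, so $F_j$ is injective on each of the four squares.

We apply Theorem~\ref{t5} with $X_j=\{-R_je^u\colon u\in Y_j\}$ and $G_j=f^{k_j}$. For $z=-R_je^u$ we have $\Lambda G_j(z)=F_j'(u)$, and logarithmic area in $z$ corresponds to area in~$u$. Thus $|\Lambda G_j|\geq3/2$ on $X_j$, and $G_j(X_j)\subset\Delta$. The condition on the intermediate iterates is the last claim of Theorem~\ref{t6}. Since a point has at most four preimages in $X_j$, condition \eqref{1c} holds with $\theta_j=4/(2-\gamma_j)^2$. Hence $\Theta_j\leq(1-\gamma_0)^{-2}<2$ for all~$j$.

The area of $Y_j$ is $4(c-3\gamma_j)^2$, so that of $\Sigma\backslash Y_j$ is at most $24c\gamma_j$. It follows that
\[
L\leq48c\sum_{j=1}^\infty\gamma_j=48c\gamma_0<c^2<\logarea X_0,
\]
which is~\eqref{1d}. By \eqref{3o} we have $|\sin\arg\Lambda G_j|\leq\gamma_j/2$ on $X_j$, which gives~\eqref{1e}.

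Finally, $f$ is bounded on the negative real axis. By a theorem of Baker \cite[p.~565]{Bak}, the Fatou set of an entire function that is bounded on a curve tending to $\infty$ has only simply connected components. Theorem~\ref{t5} now shows that $J(f)$ carries an invariant line field.
\end{proof}

\section{Remarks}

\begin{remark}
We do not control the number of singular values of the function in Theorem~\ref{t1}, and we do not settle the conjecture for functions with finitely many singular values. Theorem~\ref{t1} shows that it cannot be extended to the functions of finite order in~$\B$.
\end{remark}

\begin{remark}
Condition \eqref{1b} cannot be omitted from Theorem~\ref{t2}. The sine function satisfies \eqref{1a}, as shown in~\cite{Ber18}, but it belongs to~$\B$ and so has no invariant line field on its escaping set~\cite{Rem}.
\end{remark}

\begin{remark}
Apply Theorem~\ref{t6} with $K_j=\overline{D(0,1/10)}$, $\phi_j=0$ and $\varepsilon_j=1/10$. The proof shows that all forward images of $V=\{-R_0e^u\colon|u|<1/10\}$ lie in $\{z\colon|\re z|>4\}$, so $V\subset F(f)$ by Montel's theorem. The orbits of the points of $V$ are unbounded but do not escape, so $V$ lies in a wandering domain. This gives a proof without quasiconformal maps that wandering domains exist in~$\B$, which is due to Bishop~\cite{Bis} and, for finite order, to Mart\'i-Pete and Shishikura~\cite{MS}.
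\end{remark}

\end{document}
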